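# Testable Learning of General Massart Halfspaces under Every Log-Concave Distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that general halfspaces with Massart noise can be learned to error $\mathrm{OPT}+\epsilon$ in quasi-polynomial time under every log-concave distribution, and that the answer can be certified. Both statements were previously known only for the Gaussian distribution. Our tester-learner is not told the marginal and accepts all log-concave ones. For a constant noise rate $\eta<1/2$ it runs in time $d^{\mathrm{polylog}(\min\{1/\gamma,1/\epsilon\})}\mathrm{poly}(1/\epsilon)$, where $\gamma$ is the bias of the target. Our non-testable learner also allows $\eta=1/2$: it runs in time $d^{\mathrm{polylog}(1/\epsilon)}$ whenever the Bayes-optimal classifier is a halfspace. Earlier algorithms for that problem took time exponential in $1/\epsilon$, even for the Gaussian. Both bounds match known Statistical Query lower bounds up to the polynomial in the exponent. The main tool is an algorithmic regularity lemma. It finds quasi-polynomially many convex cells such that, for every halfspace, some of them nearly partition the space into pieces where the halfspace is almost constant or its normal direction has almost Gaussian cumulants.

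## 1 Introduction

This paper concerns the learning of general halfspaces with Massart noise when the examples come from an unknown log-concave distribution, both with and without a test of these assumptions. We begin with the two models and what is known about them.

**Halfspaces and Massart Noise.** A halfspace is a function $f(\mathbf x)=\mathrm{sign}(a(\mathbf x))$ with $a:\mathbb R^d\to\mathbb R$ affine. For a distribution $D$ on $\mathbb R^d\times\{\pm1\}$, let $\mathrm{err}_D(h)=\Pr[h(\mathbf x)\ne y]$, and let $\mathrm{OPT}$ be the infimum of this error over halfspaces. The *bias* of $f$ is $\min_{i=\pm1}\Pr[f(\mathbf x)=i]$.

**Definition 1.1 (Massart Noise [MN06]).** Let $\eta\in[0,1/2]$ and $\beta=1-2\eta$. The distribution $D$ has $\eta$-Massart noise with respect to $f^*$ if $\mathbf E[y\mid\mathbf x]\,f^*(\mathbf x)\ge\beta$ almost surely.

The case $\eta=1/2$ is called *general* Massart noise. It says only that $f^*$ is Bayes-optimal, and it contains Tsybakov noise with any parameters.

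Without assumptions on the marginal, error $\mathrm{OPT}+\epsilon$ is out of reach of efficient Statistical Query (SQ) algorithms [DK22]. For *homogeneous* halfspaces and constant $\eta<1/2$, it is attainable in polynomial time under isotropic log-concave marginals [ABHZ16, DKTZ20].

General halfspaces are harder. Under the Gaussian distribution, [DKKTZ22] gave an algorithm with complexity $d^{O_\eta(\log\min\{1/\gamma,1/\epsilon\})}\mathrm{poly}(1/\epsilon)$ for targets of bias $\gamma$, together with a matching SQ lower bound. For $\eta=1/2$ their running time is $d^{O(\log(1/\epsilon))}2^{\mathrm{poly}(1/\epsilon)}$. Under log-concave marginals, recent agnostic learners reach error $O(\mathrm{OPT})+\epsilon$ [Zhe26], or $(1+c)\mathrm{OPT}+\epsilon$ for fixed $c>0$ [DKM26]. Under Massart noise $\mathrm{OPT}$ is typically a constant, so these guarantees leave a constant excess error.

**Testable Learning.** Rubinfeld and Vasilyan [RV23] asked for learners that check their own assumptions. We use the version of [GKSV25], in which the noise assumption is checked too.

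**Definition 1.2 (Testable Learning).** An algorithm testably learns halfspaces with respect to a family $\mathcal D$ if, given samples from an arbitrary $D$, it either rejects or accepts with a hypothesis $h$, and the following hold.

1. (Soundness.) The probability that it accepts and $\mathrm{err}_D(h)>\mathrm{OPT}+\epsilon$ is at most $1/3$.
2. (Completeness.) If $D\in\mathcal D$, it accepts with probability at least $2/3$.

For Gaussian marginals and Massart noise, [GKSV25] handled homogeneous halfspaces. Diakonikolas, Iakovidis, Kane and Liu [DIKL26] handled general halfspaces in quasi-polynomial time. They asked about more general marginals, and pointed out that for general halfspaces even the non-testable problem was open. This is the question we study:

> *Can general Massart halfspaces be learned, and testably learned, in quasi-polynomial time under an arbitrary unknown log-concave distribution?*

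We answer both parts affirmatively.

### 1.1 Our Results

Throughout, $d\ge2$ and $\epsilon\in(0,1/2)$. For $\gamma\in[0,1/2]$, let $\mathcal D_{\eta,\gamma}$ consist of all $D$ whose $\mathbf x$-marginal has a log-concave density and which have $\eta$-Massart noise with respect to a halfspace of bias at least $\gamma$. The marginal need not be isotropic. Taking $\gamma=0$ allows every halfspace.

**Theorem 1.3 (Testably Learning Massart Halfspaces under Log-Concave Marginals).** Let $\eta<1/2$ and $\beta=1-2\eta$. There is an algorithm that, given $\epsilon,\eta,\gamma$, testably learns halfspaces with respect to $\mathcal D_{\eta,\gamma}$. Its hypothesis is a halfspace, and its sample complexity and running time are
$$d^{\mathrm{poly}\left(\beta^{-1}\log\min\{1/\gamma,\,1/\epsilon\}\right)}\,\mathrm{poly}(1/\epsilon).$$

The tester is universal in the sense of [GKSV23]: a single algorithm accepts every log-concave marginal. Soundness holds against all halfspaces, whatever their bias. For constant $\beta$ and $\gamma$ the running time is polynomial.

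Already for the Gaussian, SQ algorithms need complexity $d^{\Omega(\log\min\{1/\gamma,1/\epsilon\})}$ [DKKTZ22] and, when $\beta>\epsilon$, complexity $d^{\Omega(1/\beta^2)}$ [DIKL26]. So the bound has the right form. We have not optimized the polynomial in the exponent, which is much larger than the Gaussian one in [DIKL26].

The tester needs a candidate to certify. Our second theorem supplies one, and it applies to every noise rate.

**Theorem 1.4 (Learning with General Massart Noise).** Let $\eta\le1/2$. There is an algorithm that, given $\epsilon,\eta,\gamma$ and samples from any $D\in\mathcal D_{\eta,\gamma}$, outputs with probability at least $0.99$ a halfspace of error at most $\mathrm{OPT}+\epsilon$. Its sample complexity and running time are
$$d^{\mathrm{polylog}\left(\min\{1/(\beta\gamma),\,1/\epsilon\}\right)}\,\mathrm{poly}(1/\epsilon).$$
In particular, time $d^{\mathrm{polylog}(1/\epsilon)}$ suffices whenever the marginal is log-concave and some halfspace is Bayes-optimal.

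To our knowledge, the last statement is new even for the Gaussian, where it removes the factor $2^{\mathrm{poly}(1/\epsilon)}$ of [DKKTZ22] at the price of a larger power of $d$.

Both theorems rest on the following structural result.

**Theorem 1.5 (Regularity Lemma; informal version of Theorem 2.5).** Let $R\gtrsim\log(1/\zeta)$. From a large enough sample of a log-concave distribution, one can compute in time $d^{\mathrm{poly}(R)}$ a family of convex cells with the following property. For every affine $a$, the family contains disjoint cells covering all but $O(\zeta)$ of the mass. On each of these cells, either $\mathrm{sign}(a)$ is nearly constant or the first $R$ standardized cumulants of $a$ are nearly Gaussian. The only property of the sample that is used can be checked within the same time.

### 1.2 Technical Overview

The Gaussian algorithms isolate a halfspace of mass $\gamma$ by a non-negative polynomial of degree $\mathrm{polylog}(1/\gamma)$. For log-concave distributions such polynomials need not exist. Under the uniform distribution on $[0,1]$, a non-negative polynomial with half of its integral on $[1-\gamma,1]$ has degree $\Omega(\gamma^{-1/2})$. The example is far from Gaussian, however, and we turn this to our advantage.

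*Non-Gaussian directions can be listed.* By the Poincaré inequality, every slice of the $n$-th normalized cumulant tensor of an isotropic log-concave distribution has Frobenius norm at most $C^n$. Suppose the tensor has value at least $R^{-n}$ in a direction $\mathbf v$. Spectral methods give a vector whose correlation with $\mathbf v$ is about $(CR)^{-n}$, which is too small for us. We show that a random Gaussian contraction achieves roughly the $n$-th root of this quantity, namely $1/\mathrm{poly}(R)$, with probability $d^{-\mathrm{poly}(R)}$. Hence a short list correlates with *every* non-Gaussian direction.

*Regularity.* Slicing a cell along a vector correlated with $\mathbf v$ reduces the variance of $\mathbf v\cdot\mathbf x$ by a factor $1-1/\mathrm{poly}(R)$. The slices are again log-concave, so we can recurse. After $\mathrm{poly}(R)$ levels, almost all of the mass is in cells where $\mathbf v\cdot\mathbf x$ looks Gaussian or stays on one side of the threshold. We do not know $\mathbf v$, so we follow every vector in every list.

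*Testing.* In each cell we check that the candidate's correlation with the labels stays large under every reweighting by the square of a low-degree polynomial. Each competing halfspace selects its own partition. On the Gaussian-like cells of that partition, the sandwiching polynomials of [DIKL26] show that the competitor gains nothing.

*Learning.* If a candidate is suboptimal, we find a reweighting under which it is negatively correlated with the labels, and take a perceptron step. When $\eta=1/2$, sandwiching does not provide such a reweighting. We therefore also list the directions along which the labels vary. In a Gaussian-like cell, the Laplace transform of the labels is then close to a Gaussian factor times a low-degree polynomial. If no reweighting works, this polynomial is tiny on an interval. It is then tiny near the origin, so the labels carry almost no signal in that cell.

Finally, localizing to bands around the candidate's boundary replaces $\epsilon$ by $\gamma$ in the exponent.

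### 1.3 Comparison to Prior Techniques

The non-negativity test and its analysis by multiplicative sandwiching come from [DIKL26], which builds on [GKSV25]. Learning from certificates of non-optimality follows [DKKTZ21, DKKTZ22], and our update is a modified perceptron step [BFKV98]. The band argument is in the spirit of [ABL17, GKSV23].

The partitioning methods of [DKM26, DIKM26] are the closest to Theorem 1.5. They also split space recursively into convex regions, and [DKM26] also controls moment tensors through isoperimetry. They produce one partition on which the data match a reference distribution in all directions, and the tester of [DKM26] must know the marginal. Their cost grows quickly with the number $k$ of moments; in [DIKM26] it is $\exp(k^{O(k)})$. We need $k\ge\log(1/\epsilon)$. Letting the partition depend on the direction brings the cost down to $d^{\mathrm{poly}(k)}$, and we need no reference distribution. In this respect our lemma resembles decision-tree regularity on the hypercube [DSTW10].

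We use the recent proof of the Kannan–Lovász–Simonovits (KLS) conjecture [BKL26, BK26]. The tensors in Lemma B.1 are the tilt-average tensors of Song and Zhang (see [BKL26, Section 3]). That lemma is the easy converse of their criterion and is not new. Iterating the Poincaré inequality on polynomials appears in [KS17]. Random Gaussian contractions are standard in tensor decomposition [MSS16].

## 2 Preliminaries

We write $C,c$ for positive universal constants that may change from line to line, and $u_-=\max\{-u,0\}$, $u_+=\max\{u,0\}$. Logarithms are natural, $\mathrm{sign}(0)=1$, and *dyadic* numbers are integer powers of $2$. Running times count real arithmetic and standard linear-algebra operations. Tensors carry the Frobenius norm, and $\mathcal N$ is the standard Gaussian on $\mathbb R$.

For a distribution $P$ on $\mathbb R^d\times\{\pm1\}$ and $A\subseteq\mathbb R^d$, let $P(A)=\Pr[\mathbf x\in A]$, and let $P_A$ be $P$ conditioned on $\mathbf x\in A$. Let $\|p\|_P=\mathbf E_P[p^2]^{1/2}$. We call $P$ *log-concave* if its $\mathbf x$-marginal has a log-concave density. An *$m$-cell* is an intersection of at most $m$ open or closed halfspaces. For classifiers $f,h$,
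$$\mathrm{err}_P(f)-\mathrm{err}_P(h)=\mathbf E_P\big[y\,h(\mathbf x)\,\mathbb 1\{f(\mathbf x)\ne h(\mathbf x)\}\big].\tag{1}$$
We put $\bar{\mathbf x}=(1,\mathbf x)$ and identify an affine function $a$ with its coefficient vector. Thus $a(\mathbf x)=a\cdot\bar{\mathbf x}$, and $\|a\|$ is the Euclidean norm of that vector.

**Fact 2.1 (KLS; [BKL26, Theorem 1.1], after an affine map).** There is a universal $C_{\rm KLS}\ge1$ such that every log-concave $Q$ with covariance $\Sigma$ satisfies $\mathrm{Var}_Q(p)\le C_{\rm KLS}\,\mathbf E_Q[\nabla p^\top\Sigma\nabla p]$ for all polynomials $p$.

**Fact 2.2 (Multiplicative Sandwiching [DIKL26]).** For $t^*\in\mathbb R$ and $\alpha\in(0,1/2)$, there are polynomials $p_\pm$ of degree $O((|t^*|+1)^6\log^2(1/\alpha)/\alpha^2)$ such that $p_-(s)\le\mathbb 1\{s\ge t^*\}\le p_+(s)$ for all $s$, and $\mathbf E_{\mathcal N}[p_+-p_-]\le\alpha\Pr_{\mathcal N}[s\ge t^*]$.

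Set $\Lambda=2C_{\rm KLS}$.

**Definition 2.3.** $P$ is *$R$-Poincaré* if the covariance $\Sigma$ of $\mathbf x$ is invertible and $\mathrm{Var}_P(p)\le\Lambda\,\mathbf E_P[\nabla p^\top\Sigma\nabla p]$ for all polynomials $p$ of degree at most $R$.

This property is affine invariant. For an empirical distribution, it says that an explicit matrix of size $d^{O(R)}$ is positive semidefinite.

Given $\zeta\in(0,1/10]$, we always write $L=\lceil\log(1/\zeta)\rceil$ and $t_0=5\sqrt\Lambda\,L$.

**Definition 2.4 (Regular and Decided).** Fix $\zeta$ and $R$. Let $P$ be finitely supported with invertible covariance, and let $a$ be a non-constant affine function. Write $a=\sigma(t-t^*)$, where $\sigma>0$, $t^*\in\mathbb R$, and the affine function $t$ has mean $0$ and variance $1$ under $P$. Define $K_n,Y_n$ by the Taylor expansions
$$\log\mathbf E_P[e^{\lambda t}]=\frac{\lambda^2}2+\sum_{n\ge3}K_n\frac{\lambda^n}n,\qquad\frac{\mathbf E_P[ye^{\lambda t}]}{\mathbf E_P[e^{\lambda t}]}=\sum_{n\ge0}Y_n\lambda^n.$$
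We call $a$ *decided* under $P$ if $|t^*|>t_0$. We call it *regular* if $|K_n|\le R^{-n}$ for $3\le n\le R$ and $|Y_n|\le R^{-n}$ for $1\le n\le R$.

**Theorem 2.5 (Regularity Lemma).** Let $\zeta,\delta\in(0,1/10]$ and let $R\ge\max\{2L,C\}$ be an integer. There are $m\le\mathrm{poly}(R)$ and $\omega\ge2^{-\mathrm{poly}(R)}$, depending only on $\zeta$ and $R$, and a randomized algorithm with the following guarantee.

Given the uniform distribution $P$ on any $N$ labeled points, it runs in time $d^{\mathrm{poly}(R)}\mathrm{poly}(N/\delta)$. It outputs a family $\mathcal F\ni\mathbb R^d$ of $2m$-cells, each of $P$-mass at least $\omega$. With probability at least $1-\delta$ the following holds. If $P_A$ is $R$-Poincaré for every $A\in\mathcal F$, then for every non-constant affine $a$ there are disjoint cells $A\in\mathcal F$, of total mass at least $1-2\zeta$, such that $a$ is regular or decided under each $P_A$.

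The proof is in Appendix B. The next lemma, proved in Appendix A, passes between the sample and the population in all cells at once.

**Lemma 2.6 (Sampling).** Let $Q$ be log-concave, $R\ge2$, $m\ge1$, and $\xi,\omega,\delta\in(0,1/10]$. Let $P$ be the empirical distribution of $N\ge(dR/\omega)^{CR}(m/(\xi\delta))^C$ samples from $Q$. With probability at least $1-\delta$, every $2m$-cell $A$ with $P(A)\ge\omega$ satisfies:

1. $Q(A)\ge(1-\xi)P(A)$.
2. $|\mathbf E_{P_A}[\phi pq]-\mathbf E_{Q_A}[\phi pq]|\le\xi\|p\|_{Q_A}\|q\|_{Q_A}$ for $\phi\in\{1,y\}$ and all polynomials $p,q$ of degree at most $R$.
3. $P_A$ is $R$-Poincaré.

Both main algorithms begin by applying the affine map that makes a sample of size $\mathrm{poly}(d)$ isotropic. If $D$ is log-concave, Lemma 2.6 shows that afterwards, with probability at least $0.999$,
$$\tfrac12\|a\|^2\le\mathbf E_D[a(\mathbf x)^2]\le2\|a\|^2\quad\text{for all affine }a.\tag{2}$$

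## 3 Algorithm Description and Analysis

In this section we prove Theorem 1.3, assuming Theorem 1.4. We start with the band conditions, which are needed only when $\gamma>\epsilon$. For an affine $\ell$ with $\|\ell\|=1$, let $B_s^\pm=\{\mathbf x:0<\pm\ell(\mathbf x)\le s\}$.

**Definition 3.1 (Balanced).** Let $0<s_{\min}<\kappa\le1$. The pair $(P,\ell)$ is *$(\kappa,s_{\min})$-balanced* if $P(\ell=0)=0$, if $\mathbf E_P[a^2]\le4\|a\|^2$ for all affine $a$, and if the following hold for all dyadic $s\in[s_{\min},\kappa]$, both $B\in\{B_s^+,B_s^-\}$, and all affine $a$:

- (B1) $P(B)\ge\kappa s$ and $\mathbf E_P[a^2\mathbb 1_B]\le s\|a\|^2/\kappa$.
- (B2) $\|a\|_{P_B}\ge\kappa\|a\|$ if $a\perp\ell$.
- (B3) $\big|\mathbf E_P[a\mid B_s^+]-\mathbf E_P[a\mid B_s^-]\big|\le s\|a\|/\kappa$.
- (B4) $P_B$ is $2$-Poincaré.

For an empirical distribution these conditions are eigenvalue computations. The next two lemmas are proved in Appendix C. Let $c_0=1/(80\Lambda)$, $c_1=1/(40\sqrt\Lambda)$ and $c_2=c_0c_1$.

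**Lemma 3.2.** For each $\gamma\in(0,1/2]$ there is $\kappa=\gamma^{O(1)}$ with the following property. Let $D$ be log-concave and satisfy (2). Let $\|\ell\|=1$, and let $\mathrm{sign}(\ell)$ have bias at least $\gamma/2$. Then $(D,\ell)$ is $(\kappa,s_{\min})$-balanced for every $s_{\min}\in(0,\kappa)$. The same holds with probability at least $0.99$ for the empirical distribution of at least $\mathrm{poly}(d/s_{\min})$ samples.

**Lemma 3.3 (Disagreement Is Localized).** Let $(P,\ell)$ be $(\kappa,s_{\min})$-balanced with $s_{\min}=c_1\kappa^3\epsilon/50$. Let $\|a\|=1$, $\Delta=\|a-\ell\|$ and $\mathcal E=\{\mathrm{sign}(a)\ne\mathrm{sign}(\ell)\}$. If $P(\mathcal E)\ge\epsilon/2$, then $\Delta\ge\kappa\epsilon/50$, and:

- (a) For every dyadic $s\ge s_{\min}$, we have $P(|\ell|\le s)\le4s/\kappa$ and $P(\mathcal E\cap\{|\ell|>s\})\le16\Delta^2/(\kappa s)$.
- (b) For some dyadic $s\in[s_{\min},\kappa]$ with $s\ge c_1\kappa^2\Delta$ and some $B\in\{B_s^+,B_s^-\}$, we have $P_B(\mathcal E)\ge c_0$.

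> **Algorithm 1: CellTest$(P,\beta,\zeta,\delta)$**
>
> 1. Let $R$ be the smallest even integer above $Ct_0^6\log^2(12/\beta)/\beta^2$.
> 2. Compute the family $\mathcal F$ of Theorem 2.5.
> 3. For every $A\in\mathcal F$:
>    - **Poincaré test:** *Reject* unless $P_A$ is $R$-Poincaré.
>    - **Non-negativity test:** *Reject* unless $\mathbf E_{P_A}[(y-\beta/2)q^2]\ge0$ for all polynomials $q$ of degree at most $R/2$.
> 4. *Accept*.

> **Algorithm 2: Testable learner**
>
> 1. Make a sample of size $\mathrm{poly}(d)$ isotropic. *Reject* if its covariance is singular.
> 2. If $\gamma\le\epsilon$, set $\zeta=\epsilon/20$. Otherwise take $\kappa$ from Lemma 3.2, and set $s_{\min}=c_1\kappa^3\epsilon/50$, $s_{\max}=2048/(c_2\beta\kappa^4)$ and $\zeta=10^{-6}c_2^2\beta^2\kappa^8$.
> 3. With $R,\omega$ as in Algorithm 1, set $\epsilon_1=\omega\beta^2C^{-R}$ and $\epsilon'=\beta\epsilon_1\epsilon^C$. Run the learner of Theorem 1.4 with accuracy $\epsilon'$ to obtain $h=\mathrm{sign}(\ell)$ with $\|\ell\|=1$. *Reject* if it fails to return a halfspace within its time bound.
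> 4. Let $P$ be the empirical distribution of $N$ fresh samples.
> 5. If $\gamma\le\epsilon$, the *regions* are those of $\{h=1\}$ and $\{h=-1\}$ that have $P$-mass at least $\epsilon/10$. Otherwise, *Reject* unless $(P,\ell)$ is $(\kappa,s_{\min})$-balanced, and let the regions be the sets $B_s^\pm$ for dyadic $s\in[s_{\min},s_{\max}]$.
> 6. For every region $B$, run CellTest on $P_B$ with each label $y$ replaced by $yh(\mathbf x)$. *Reject* if any run rejects.
> 7. *Accept* and output $h$.

**Parameter Description.** We take $1/\delta$ to be $100$ times the number of regions, and $N=d^{\mathrm{poly}(R)}\mathrm{poly}(1/\epsilon)$ sufficiently large. In both cases $R$ and $\log(1/\epsilon_1)$ are at most $\mathrm{poly}(\beta^{-1}\log\min\{1/\gamma,1/\epsilon\})$. Step 3 costs $d^{\mathrm{polylog}(1/\epsilon')}$ if $\gamma\le\epsilon$, and $d^{\mathrm{polylog}(1/(\beta\gamma))}\mathrm{poly}(1/\epsilon')$ otherwise. Each test in Algorithm 1 checks that a matrix of size $d^{O(R)}$ is positive semidefinite. The total cost is therefore as claimed in Theorem 1.3.

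### 3.1 Proof of Correctness

**Proposition 3.4 (Completeness).** If $D\in\mathcal D_{\eta,\gamma}$, then Algorithm 2 accepts with probability at least $2/3$.

*Proof.* With probability at least $0.98$, (2) holds and the learner succeeds. By (1) we then have $D(h\ne f^*)\le\epsilon'/\beta=\epsilon_1\epsilon^C$. If $\gamma>\epsilon$, it follows that $h$ has bias at least $\gamma/2$, so Step 5 passes with probability at least $0.99$ by Lemma 3.2. In both cases, with probability at least $0.99$, every region $B$ has $D(B)\ge\epsilon^C$ and contains at least $ND(B)/2$ sample points.

Fix a region $B$, and let $Q$ be the law of $(\mathbf x,yh(\mathbf x))$ given $\mathbf x\in B$. It is log-concave, and the relabeled points in $B$ are independent samples from it. Its conditional mean label $g(\mathbf x)$ satisfies $g\ge\beta$ outside a set of $Q$-mass at most $\epsilon_1$.

Apply Lemma 2.6 with $\xi=\beta/10$. With probability at least $1-\delta$, every cell $A\in\mathcal F$ passes the Poincaré test and has $Q(A)\ge\omega/2$. By Cauchy–Schwarz and Fact A.2, every $q$ of degree at most $R/2$ satisfies
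$$\mathbf E_{Q_A}[gq^2]\ge\beta\|q\|_{Q_A}^2-2\,\mathbf E_{Q_A}[q^4]^{1/2}\sqrt{2\epsilon_1/\omega}\ge0.9\beta\|q\|_{Q_A}^2.$$
The quantity in the non-negativity test is thus at least $(0.9\beta-0.5\beta-1.5\xi)\|q\|_{Q_A}^2\ge0$. A union bound over the regions finishes the proof. ∎

**Proposition 3.5 (Soundness).** For every $D$, the probability that Algorithm 2 accepts and $\mathrm{err}_D(h)>\mathrm{OPT}+\epsilon$ is at most $1/3$.

The main step is the following lemma, which makes no assumption on $P$.

**Lemma 3.6 (Passing CellTest Gives an Advantage on Every Halfspace).** For every empirical distribution $P$, the following holds with probability at least $1-\delta$. If CellTest accepts, then for every $H$ that is an open or closed halfspace, $\emptyset$, or $\mathbb R^d$,
$$\mathbf E_P[(y-\beta/4)\mathbb 1_H]\ge-6\zeta.$$

*Proof.* On the finite support of $P$, the set $H$ agrees with $\{a\ge0\}$ for some non-constant $a$. Take the cells that Theorem 2.5 provides for $a$. The uncovered points contribute at least $-4\zeta$. It suffices to show $\mathbf E_{P_A}[(y-\beta/4)\mathbb 1_H]\ge-2\zeta$ for each of these cells $A$. In the notation of Definition 2.4 for $P_A$, we have $H=\{t\ge t^*\}$.

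Suppose $a$ is decided. By Lemma A.3, either $P_A(H)\le\zeta$ or $P_A(H)\ge1-\zeta$. In the first case the claim is immediate. In the second it follows from the non-negativity test with $q=1$.

Otherwise $a$ is regular and $|t^*|\le t_0$. Take $p_\pm$ from Fact 2.2 with $\alpha=\beta/12$. Their degrees are at most $R$. Both $p_+-p_-$ and $p_+$ are non-negative, so Lemma A.4(i) gives
$$\mathbf E_{P_A}[(p_+-p_-)(t)]\le\tfrac32\mathbf E_{\mathcal N}[p_+-p_-]\le\tfrac32\alpha\,\mathbf E_{\mathcal N}[p_+]\le\tfrac\beta4\mathbf E_{P_A}[p_+(t)].$$
A non-negative univariate polynomial is a sum of squares. Hence the non-negativity test gives $\mathbf E_{P_A}[yp_+(t)]\ge\frac\beta2\mathbf E_{P_A}[p_+(t)]$. Since $0\le p_+-\mathbb 1_H\le p_+-p_-$,
$$\mathbf E_{P_A}[y\mathbb 1_H]\ge\mathbf E_{P_A}[yp_+]-\mathbf E_{P_A}[p_+-p_-]\ge\tfrac\beta4\mathbf E_{P_A}[p_+]\ge\tfrac\beta4P_A(H).\qquad∎$$

*Proof of Proposition 3.5.* By the VC bound, with probability at least $0.99$ all halfspaces $f$ satisfy $|\mathrm{err}_P(f)-\mathrm{err}_D(f)|\le\epsilon/4$. With probability at least $0.99$, the conclusion of Lemma 3.6 holds in every run. Assume both events, and assume that the algorithm accepts.

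Fix $f=\mathrm{sign}(a)$ with $\|a\|=1$, and let $\mathcal E=\{f\ne h\}$. By (1), it suffices to prove $\mathbf E_P[yh\mathbb 1_{\mathcal E}]\ge-\epsilon/2$. Since $h$ is constant on each region $B$, the set $\mathcal E$ agrees on $B$ with a set $H$ as in Lemma 3.6. Therefore
$$\mathbf E_P[(yh-\beta/4)\mathbb 1_{\mathcal E\cap B}]\ge-6\zeta P(B).\tag{3}$$
If $\gamma\le\epsilon$, summing (3) over the regions gives $\mathbf E_P[yh\mathbb 1_{\mathcal E}]\ge-6\zeta-\epsilon/10\ge-\epsilon/2$.

Now let $\gamma>\epsilon$. We may assume $P(\mathcal E)\ge\epsilon/2$. Lemma 3.3(b) and (B1) give $P(\mathcal E)\ge c_2\kappa^3\Delta$. Let $s$ be the smallest dyadic number that is at least $512\Delta/(c_2\beta\kappa^4)$. Since $\kappa\epsilon/50\le\Delta\le2$, it lies in $[s_{\min},s_{\max}]$. Apply (3) to $B_s^+$ and $B_s^-$, and then Lemma 3.3(a):
$$\mathbf E_P[(yh-\beta/4)\mathbb 1_{\mathcal E}]\ge-\frac{24\zeta s}\kappa-\frac{32\Delta^2}{\kappa s}\ge-\frac\beta{16}P(\mathcal E)-\frac\beta{16}P(\mathcal E).$$
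Hence $\mathbf E_P[yh\mathbb 1_{\mathcal E}]\ge0$. ∎

## 4 Learning with General Massart Noise

In this section we prove Theorem 1.4. We write $g(\mathbf x)=\mathbf E[y\mid\mathbf x]$.

### 4.1 Finding a Certificate

**Proposition 4.1 (Certificate).** Let $\epsilon_0>0$ be below a small universal constant, and let $\delta\le1/10$. There are $\tau\ge2^{-\mathrm{polylog}(1/\epsilon_0)}$ and an algorithm with complexity $d^{\mathrm{polylog}(1/\epsilon_0)}\mathrm{poly}(1/\delta)$ that, given samples from a log-concave $Q$, outputs either a function $T$ or nothing. With probability at least $1-2\delta$:

1. Any output satisfies $T\ge0$, $\mathbf E_Q[T^4]\le1$ and $\mathbf E_Q[yT]\le-\tau$.
2. There is an output whenever $\mathbf E_Q[g_-]\ge\epsilon_0$ and $ga\ge0$ almost surely for some nonzero affine $a$.

*Proof.* Set
$$\zeta=\epsilon_0/10,\qquad r=\lceil4t_0\rceil,\qquad R=1600r^2,\qquad\xi=R^{-3R},\qquad\tau_0=R^{-2R}/2.$$
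Draw a sample $P$ as in Lemma 2.6, compute $\mathcal F$, and assume the conclusions of Lemma 2.6 and Theorem 2.5. By an eigenvalue computation, search for $A\in\mathcal F$ and $q$ of degree at most $R/2$ with
$$\mathbf E_{P_A}[q^2]=1,\qquad\mathbf E_{P_A}[yq^2]\le-\tau_0.\tag{4}$$
Any such pair has $\|q\|_{Q_A}^2\le2$, $\mathbf E_{Q_A}[yq^2]\le-\tau_0/2$ and $Q(A)\ge\omega/2$. By Fact A.2, the output $T=C^{-R}\mathbb 1_Aq^2$ then satisfies item 1.

It remains to show that a pair satisfying (4) exists under the hypothesis of item 2. If $a$ is constant, then $g\le0$, and $A=\mathbb R^d$ with $q=1$ works. Otherwise, the cells that Theorem 2.5 provides for $a$ have total $Q$-mass at least $1-3\zeta$. So one of them, $A$, has
$$\mathbf E_{Q_A}[g_-]\ge7\zeta.\tag{5}$$
Write $a=\sigma(t-t^*)$ as in Definition 2.4 for $P_A$, so that $g\cdot(t-t^*)\ge0$. Under $Q_A$, the variable $t$ is log-concave, with mean in $[-1,1]$ and variance in $[1/2,2]$. By Fact A.1, its density is at most $2$, and $Q_A(|t|\ge t_0)\le\zeta$.

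**Case 1: $a$ is decided.** If $t^*<-t_0$, then $\mathbf E_{Q_A}[g_-]\le\zeta$, contrary to (5). If $t^*>t_0$, then $\mathbf E_{Q_A}[g_+]\le\zeta$. Hence $\mathbf E_{Q_A}[y]\le-6\zeta$, and $q=1$ satisfies (4).

**Case 2: $a$ is regular and $|t^*|\le t_0\le r/4$.** Let $\chi_n=\mathbf E_{P_A}[yHe_n(t)]/n!$, where $He_n$ is the monic Hermite polynomial. Lemma A.4(ii) gives $|\chi_n|\le(2/R)^n$ for $n\le R$. Define
$$G=\sum_{n\le R}\chi_nHe_n,\qquad\chi(\lambda)=\sum_{n\le R}\chi_n\lambda^n.$$
Then $\mathbf E_{P_A}[yp(t)]=\mathbf E_{\mathcal N}[Gp]$ for every $p$ of degree at most $R$. Also $\mathbf E_{\mathcal N}[G^2]=\sum_{n\le R}n!\chi_n^2\le2$, and
$$F(\lambda):=\mathbf E_{s\sim\mathcal N}\big[G(s)e^{\lambda(s-t^*)}\big]=e^{\lambda^2/2-\lambda t^*}\chi(\lambda).$$

*Step 1: approximating the exponential.* Fix $\lambda\in[-2r,-r]$. Put $u=\lambda(s-t^*)$ and $p_n(s)=\sum_{j\le n}u^j/j!$ for $n\in\{R-1,R\}$. We have $|e^u-p_n(s)|\le e^{|u|}|u|^{n+1}/(n+1)!$ and $|u|\le2r|s|+r^2/2$. Under $\mathcal N$, the $L^4$ norm of $e^{|u|}$ is at most $e^{9r^2}$, and the $L^{4(n+1)}$ norm of $u$ is at most $5r\sqrt{n+1}$. Therefore
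$$\|e^u-p_n\|_{\mathcal N}\le e^{9r^2}\big(5er/\sqrt{n+1}\big)^{n+1}\le e^{9r^2-R}\le\tfrac12,$$
and by Cauchy–Schwarz,
$$\big|F(\lambda)-\mathbf E_{P_A}[yp_n(t)]\big|\le1.\tag{6}$$
Under $Q_A$, the $L^{2R}$ norm of $t-t^*$ is at most $CR$ by Fact A.1. Hence $\|p_n(t)\|_{Q_A}\le e(2CrR)^R\le R^{2R}$.

*Step 2: an upper bound on $F$.* The Taylor polynomials of $e^u$ of even degree are positive, so those of odd degree are increasing in $u$. Since $\lambda<0$, it follows that $g\cdot(p_{R-1}(t)-1)\le0$. Thus $\mathbf E_{Q_A}[yp_{R-1}(t)]\le1$. Lemma 2.6 and (6) give $F(\lambda)\le3$.

*Step 3: a lower bound on $F$, or a certificate.* Suppose that $\mathbf E_{P_A}[yp_R(t)]<-1$ for some $\lambda\in[-2r,-r]$. The polynomial $p_R$ is a sum of squares, and $\mathbf E_{P_A}[p_R(t)]\le2R^{2R}=1/\tau_0$. So one of these squares satisfies (4) after rescaling, and we are done. Otherwise, (6) gives $F\ge-2$ on the whole interval. We show that this is impossible.

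*Step 4: the contradiction.* Since $|F|\le3$ and $|t^*|\le r/4$, we have $|\chi|\le3e^{-r^2/4}$ on $[-2r,-r]$. The terms of $\chi$ of degree above $r$ contribute at most $\sum_{n>r}(4r/R)^n\le(400r)^{-r}$ there. So the degree-$r$ truncation of $\chi$ is at most $100^{-r}$ in absolute value on this interval.

Bernstein's lemma states that a polynomial of degree $r$ bounded by $1$ on $[-1,1]$ is bounded by $(|z|+\sqrt{|z|^2+1})^r$ at every $z\in\mathbb C$. We apply it with $z=(2\lambda+3r)/r$. On the unit circle $|\lambda|=1$ we have $|z|\le5$, so the truncation is at most $(11/100)^r\le9^{-r}$ there. Cauchy's estimate gives $|\chi_0|,|\chi_1|\le9^{-r}$. Consequently
$$\mathbf E_{Q_A}\big[|g|\,|t-t^*|\big]=\mathbf E_{Q_A}[y(t-t^*)]\le\chi_1-t^*\chi_0+\xi r\le e^{-r}\le\zeta^{20}.$$
On the other hand, $Q_A(|t-t^*|\le\zeta)\le4\zeta$. By (5), the left side is then at least $3\zeta^2$, a contradiction. ∎

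### 4.2 Proof of Theorem 1.4

Assume (2), and write $f^*=\mathrm{sign}(\ell^*)$ with $\|\ell^*\|=1$. Let $\epsilon_0=c\max\{\epsilon,\beta\gamma\}$ and $s_0=\epsilon^C$. Given a unit $\ell$ and $h=\mathrm{sign}(\ell)$, the *regions* of $\ell$ are now the convex sets $\{s_0<\pm\ell\le s\}$, where $s=\infty$ or $s\in[s_0,1]$ is dyadic.

**Claim 4.2.** If $\mathrm{err}_D(h)>\mathrm{OPT}+\epsilon/2$, then some region $B$ has $D(B)\ge s_0$ and $\mathbf E_{D_B}[(gh)_-]\ge\epsilon_0$.

*Proof.* By (1), the excess error is $X=\mathbf E_D[(gh)_-]=\mathbf E_D[|g|\mathbb 1\{h\ne f^*\}]$. By Fact A.2, $D(|\ell|\le s_0)=O(s_0)\le X/2$. So one of the two regions with $s=\infty$ carries at least $X/4$ of this expectation. This proves the claim if $X\ge\beta\gamma/2$.

Otherwise $\gamma>\epsilon$ and $\epsilon/2\le D(h\ne f^*)<\gamma/2$. In particular, $h$ has bias at least $\gamma/2$. Lemmas 3.2 and 3.3(b), applied to $D$, give a set $B_s^\pm$ of mass at least $\kappa s_{\min}\ge\epsilon^{O(1)}$ on which $h\ne f^*$ with conditional probability at least $c_0$. Removing $\{|\ell|\le s_0\}$ deletes at most a $c_0/2$ fraction of its mass. The remaining region has $\mathbf E_{D_B}[(gh)_-]\ge c_0\beta/2$. ∎

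**One iteration.** Estimate the masses of the regions of $\ell$. Keep a collection that includes all regions of mass at least $s_0$ and none of mass below $s_0/4$. For each kept region $B$, use rejection sampling to run Proposition 4.1 on $D_B$ with labels $yh$. Since $h$ is constant on $B$, the sign hypothesis of that proposition holds with $a=\pm\ell^*$. If no call produces an output, stop. By Claim 4.2, the excess error of $h$ is then at most $\epsilon/2$.

Otherwise take an output $T$, from a region $B$. Put
$$T'=\frac{s_0\mathbb 1_BT}{|\ell|},\qquad\mathbf c=\mathbf E_D[T'y\bar{\mathbf x}],\qquad\tau'=\frac{s_0^2\tau}4.$$
Then $\mathbf c\cdot\ell\le-\tau'$ and $\mathbf c\cdot\ell^*=\mathbf E_D[T'g\ell^*]\ge0$. Since $\mathbf E_D[T'^4]\le1$, we have $\|\mathbf c\|\le\sqrt2$ and $\mathbf E_D\|T'\bar{\mathbf x}\|^2=O(d)$. By Chebyshev's inequality, $\mathrm{poly}(d/(\tau'\delta))$ samples give, with probability at least $1-\delta$, an estimate $\hat{\mathbf c}$ with error at most $\tau'/(100\sqrt{d+1})$. Let $\ell'=\ell+\sigma\hat{\mathbf c}$ with $\sigma=\tau'/8$, and continue with $\ell'/\|\ell'\|$.

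**Progress.** If $\ell\cdot\ell^*\ge1/\sqrt{d+1}$, then
$$\|\ell'\|^2\le1-1.98\sigma\tau'+4\sigma^2=1-1.48\sigma\tau',\qquad\ell'\cdot\ell^*\ge(1-0.01\sigma\tau')\,\ell\cdot\ell^*.$$
So each iteration multiplies $\ell\cdot\ell^*$ by at least $1+\tau'^2/16$, and the run stops within $O(\log(d+1)/\tau'^2)$ iterations.

We run this many iterations from each of the $2(d+1)$ signed basis vectors. One of them has correlation at least $1/\sqrt{d+1}$ with $\ell^*$. Among the final halfspaces, we output the one with the least error on $\mathrm{poly}(d/\epsilon)$ fresh samples. Taking $1/\delta$ to be a large multiple of the total number of calls keeps the failure probability below $0.01$. The total cost is $d^{\mathrm{polylog}(1/\epsilon_0)}\mathrm{poly}(1/\epsilon)$. ∎

## 5 Conclusions

Up to the polynomial in the exponent, the SQ lower bounds for learning and testably learning Gaussian Massart halfspaces are matched under every log-concave distribution. Determining the exponent remains open. In particular, we do not know whether time $d^{O(\log(1/\epsilon))}$ suffices in Theorem 1.4, or whether some log-concave marginals are harder than the Gaussian. Our argument relies on the closure of log-concave distributions under conditioning on convex sets, so it does not cover discrete marginals such as the hypercube.

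# Appendix

Appendix A collects standard facts and proves Lemma 2.6. Appendix B proves the regularity lemma. Appendix C proves Lemmas 3.2 and 3.3.

## A Omitted Facts and Preliminaries

**Fact A.1 ([LV07, KLT09]).** Log-concavity is preserved by surjective affine maps, by conditioning on convex sets, and by integrating out variables. A log-concave random variable $t$ with mean $0$ and variance $1$ has density at most $1$, and $\Pr[|t|\ge s]\le e^{1-s}$. An isotropic log-concave density on $\mathbb R^2$ is at least $c$ on the centered disc of radius $1/9$, and at most $Ce^{-c\|\mathbf z\|}$ at every $\mathbf z$.

**Fact A.2 ([CW01]).** Let $Q$ be log-concave and let $p\ne0$ have degree at most $R$, where $R\ge1$. Then $\mathbf E_Q[p^8]^{1/8}\le C^R\|p\|_Q$, and $Q(|p|\le s^R\|p\|_Q)\le CRs$ for all $s>0$.

**Lemma A.3.** If $P$ is $2$-Poincaré, then $\mathbf E_P[a^4]\le5\Lambda\,\mathbf E_P[a^2]^2$ for every affine $a$. If $P$ is $R$-Poincaré with $R\ge2L$, then $P(|t|\ge t_0)\le\zeta$ for every affine $t$ with mean $0$ and variance $1$.

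*Proof.* Applied to $a^k$, the Poincaré inequality reads $\mathrm{Var}(a^k)\le\Lambda k^2\,\mathrm{Var}(a)\,\mathbf E[a^{2k-2}]$. The case $k=2$ gives the first claim.

For $t$ it gives $\|t\|_{L^{2k}}^{2k}\le\|t\|_{L^k}^{2k}+\Lambda k^2\|t\|_{L^{2k}}^{2k-2}$, and hence $\|t\|_{L^{2k}}^2\le\|t\|_{L^k}^2+\Lambda k^2$. By induction, $\|t\|_{L^{2k}}^2\le2\Lambda k^2$ for powers of two $k\le R$. Choose such a $k$ in $[L,2L)$. Markov's inequality gives $P(|t|\ge t_0)\le(8/25)^k\le e^{-L}$. ∎

The monic Hermite polynomials are defined by $\sum_nHe_n(s)\lambda^n/n!=e^{\lambda s-\lambda^2/2}$. They are orthogonal under $\mathcal N$, with $\mathbf E_{\mathcal N}[He_n^2]=n!$. Every polynomial satisfies $p=\sum_n\mathbf E_{\mathcal N}[p^{(n)}]He_n/n!$ and $\|p'\|_{\mathcal N}\le\sqrt{\deg p}\,\|p\|_{\mathcal N}$.

**Lemma A.4 (Regular Directions Look Gaussian).** Let $R\ge36$, and let $a=\sigma(t-t^*)$ be regular under $P$.

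- (i) Every non-negative univariate $p$ of degree at most $R$ satisfies $\frac12\mathbf E_{\mathcal N}[p]\le\mathbf E_P[p(t)]\le\frac32\mathbf E_{\mathcal N}[p]$.
- (ii) The numbers $\chi_n=\mathbf E_P[yHe_n(t)]/n!$ satisfy $|\chi_n|\le(2/R)^n$ for $0\le n\le R$.

*Proof.* Let $\mu_n=\mathbf E_P[He_n(t)]/n!$. As power series,
$$\sum_n\mu_n\lambda^n=\exp\Big(\sum_{n\ge3}K_n\frac{\lambda^n}n\Big),\qquad\sum_n\chi_n\lambda^n=\Big(\sum_nY_n\lambda^n\Big)\Big(\sum_n\mu_n\lambda^n\Big).$$
Up to order $R$, the first series is dominated coefficientwise by $\exp(\sum_{n\ge1}(\lambda/R)^n/n)=(1-\lambda/R)^{-1}$. So $|\mu_n|\le R^{-n}$. Since $|Y_0|\le1$, we get $|\chi_n|\le(n+1)R^{-n}$, which proves (ii).

For (i), it suffices to treat $p=q^2$. Leibniz's rule gives $|\mathbf E_{\mathcal N}[p^{(n)}]|\le(2\sqrt R)^n\mathbf E_{\mathcal N}[p]$. We have $\mathbf E_P[p(t)]=\sum_{n\le R}\mu_n\mathbf E_{\mathcal N}[p^{(n)}]$ with $\mu_0=1$. The relative error is thus at most $\sum_{n\ge1}(2/\sqrt R)^n\le1/2$. ∎

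*Proof of Lemma 2.6.* Let $\psi_1,\dots,\psi_M$ be an orthonormal basis in $L^2(Q)$ of the polynomials of degree at most $R$, so $M\le(d+1)^R$. By Fact A.2, each function $F=\phi\psi_i\psi_j$ has $\|F\|_Q\le C^R$. The $2m$-cells cut out at most $N^{O(md)}$ subsets of $N$ points. Symmetrization and the maximal inequality for finite classes give
$$\mathbf E\sup_A\big|(\mathbf E_P-\mathbf E_Q)[\mathbb 1_AF]\big|\le C^R\sqrt{md\log N/N}.$$
By Markov's inequality, with probability at least $1-\delta$ the sum of these $2M^2$ suprema is at most $\varepsilon=2M^2C^R\delta^{-1}\sqrt{md\log N/N}$. On this event,
$$\big|(\mathbf E_P-\mathbf E_Q)[\mathbb 1_A\phi pq]\big|\le\varepsilon\|p\|_Q\|q\|_Q$$
for all $A,\phi,p,q$. In particular $|P(A)-Q(A)|\le\varepsilon\le\xi\omega$, which gives item 1.

Since $Q(A)\ge\omega/2$, Fact A.2 with $s=\omega/(4CR)$ gives $\|p\|_{Q_A}^2\ge\frac12s^{2R}\|p\|_Q^2$. The difference in item 2 is therefore at most $(\varepsilon/\omega)(2s^{-2R}+1)\|p\|_{Q_A}\|q\|_{Q_A}$. Our choice of $N$ makes the prefactor at most $\xi$.

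By item 2, the second moment of any polynomial of degree at most $R$ under $P_A$ is within a factor $1\pm\xi$ of that under $Q_A$. The same holds for variances, since $\mathrm{Var}(p)=\min_b\mathbf E[(p-b)^2]$, and hence for covariance matrices. So Fact 2.1 for $Q_A$ transfers to $P_A$ with a loss of $(1+\xi)/(1-\xi)^2\le2$. ∎

## B Proof of the Regularity Lemma

Let $P$ be finitely supported, isotropic and $R$-Poincaré, and let $Z(\theta)=\mathbf E_P[e^{\theta\cdot\mathbf x}]$. Define symmetric tensors $\mathbf K_n,\mathbf Y_n$ of order $n$ by
$$\log Z(\theta)=\sum_{n\ge2}\frac1n\langle\mathbf K_n,\theta^{\otimes n}\rangle,\qquad\frac{\mathbf E_P[ye^{\theta\cdot\mathbf x}]}{Z(\theta)}=\sum_{n\ge0}\langle\mathbf Y_n,\theta^{\otimes n}\rangle.$$
For $t=\mathbf v\cdot\mathbf x$ with $\|\mathbf v\|=1$, the numbers in Definition 2.4 are $K_n=\langle\mathbf K_n,\mathbf v^{\otimes n}\rangle$ and $Y_n=\langle\mathbf Y_n,\mathbf v^{\otimes n}\rangle$. Call $\mathbf v$ *irregular* if $t$ is not regular.

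**Lemma B.1.** For $1\le n\le R$ we have $\|\mathbf Y_n\|\le\Lambda^{n/2}$. For $2\le n\le R$ and all $\mathbf u$ we have $\|\mathbf K_n(\mathbf u,\cdot,\dots,\cdot)\|\le\Lambda^{n/2}\|\mathbf u\|$.

*Proof.* Define symmetric tensor-valued polynomials $\mathbf A_n$ of degree $n$ by $e^{\theta\cdot\mathbf x}/Z(\theta)=\sum_n\langle\mathbf A_n(\mathbf x),\theta^{\otimes n}\rangle$. Then $\mathbf A_0=1$ and $\mathbf E_P[\mathbf A_n]=0$ for $n\ge1$.

Differentiating in $x_i$ gives $\partial_i\langle\mathbf A_n,\mathbf S\rangle=\langle\mathbf A_{n-1},\mathbf S(\mathbf e_i,\cdot)\rangle$ for $\mathbf S=\theta^{\otimes n}$. By linearity this holds for every symmetric $\mathbf S$. The Poincaré inequality and induction give
$$\|\langle\mathbf A_n,\mathbf S\rangle\|_P^2\le\Lambda\sum_i\|\langle\mathbf A_{n-1},\mathbf S(\mathbf e_i,\cdot)\rangle\|_P^2\le\Lambda^n\|\mathbf S\|^2.$$
By duality, $\|\mathbf E_P[\phi\mathbf A_n]\|\le\Lambda^{n/2}\|\phi\|_P$ for every $\phi$. Now $\mathbf Y_n=\mathbf E_P[y\mathbf A_n]$. Differentiating $\log Z$ in the direction $\mathbf u$ shows that $\mathbf K_n(\mathbf u,\cdot)=\mathbf E_P[(\mathbf u\cdot\mathbf x)\mathbf A_{n-1}]$. ∎

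The next lemma turns a correlation $J^{-k}$ with a tensor of order $k$ into a correlation of about $1/J$ with a vector.

**Lemma B.2 (Random Contraction).** Let $\mathbf S\ne0$ be a tensor of order $k\ge1$, not necessarily symmetric. Suppose that $|\mathbf S(\mathbf v,\dots,\mathbf v)|\ge J^{-k}\|\mathbf S\|$ for a unit vector $\mathbf v$ and some $J\ge1$. Then there is a slot $i\in[k]$ such that, for independent standard Gaussian vectors $\mathbf z_j$, the vector
$$\mathbf u=\mathbf S(\mathbf z_1,\dots,\mathbf z_{i-1},\,\cdot\,,\mathbf z_{i+1},\dots,\mathbf z_k)$$
satisfies $|\mathbf u\cdot\mathbf v|>\|\mathbf u\|/(2J)$ with probability at least $e^{-10J^2k}$.

*Proof.* Let $s^2=2J^2$, and for $0\le i\le k$ define
$$\Psi_i=\mathbf E\big[\mathbf S(\mathbf z_1+s\mathbf v,\dots,\mathbf z_i+s\mathbf v,\mathbf z_{i+1},\dots,\mathbf z_k)^2\big].$$
Then $\Psi_0=\|\mathbf S\|^2$. By Jensen's inequality, $\Psi_k\ge s^{2k}\mathbf S(\mathbf v,\dots,\mathbf v)^2\ge2^k\Psi_0$.

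Let $\tilde{\mathbf u}$ be the contraction at slot $i$ with $\mathbf z_1,\dots,\mathbf z_{i-1}$ shifted by $s\mathbf v$. Averaging over $\mathbf z_i$ gives
$$\Psi_{i-1}=\mathbf E\|\tilde{\mathbf u}\|^2,\qquad\Psi_i=\Psi_{i-1}+s^2\,\mathbf E[X],\qquad\text{where }X=(\tilde{\mathbf u}\cdot\mathbf v)^2.$$
In particular all $\Psi_i$ are positive. Choose $i$ with $\Psi_i\ge2\Psi_{i-1}$, so that $\mathbf E[X]\ge\mathbf E\|\tilde{\mathbf u}\|^2/(2J^2)>0$.

Let $\tilde\pi$ be the probability of the event $X>\|\tilde{\mathbf u}\|^2/(4J^2)$. The complement of this event contributes at most half of $\mathbf E[X]$. So $\mathbf E[X]/2\le\sqrt{\tilde\pi\,\mathbf E[X^2]}$. Gaussian hypercontractivity gives $\mathbf E[X^2]\le9^k\mathbf E[X]^2$, and hence $\tilde\pi\ge9^{-k}/4$.

The likelihood ratio of the shifted to the unshifted Gaussians has second moment $e^{(i-1)s^2}$. By Cauchy–Schwarz, the probability of the event without the shifts is at least $\tilde\pi^2e^{-2J^2k}\ge e^{-10J^2k}$. ∎

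From now on, let $J=e(R\sqrt\Lambda)^3$ and $\rho=1/(4J)$.

**Lemma B.3 (Listing the Irregular Directions).** One can compute a list of $\Xi=d^{O(R^7)}\log(1/\delta)$ unit vectors, in time polynomial in $\Xi$ and the support size of $P$, with the following property. Except with probability $\delta^{d^R}$, every irregular $\mathbf v$ has $|\mathbf u\cdot\mathbf v|\ge\rho$ for some $\mathbf u$ in the list.

*Proof.* If $|Y_n|>R^{-n}$ for some $1\le n\le R$, then $\mathbf Y_n$ and $\mathbf v$ satisfy the hypothesis of Lemma B.2, by Lemma B.1.

The norm of $\mathbf K_n$ may carry an extra factor $\sqrt d$, which we remove with a trace power. For $3\le n\le R$ and $I\in[d]^{n-2}$, let $\mathbf M_I$ be the symmetric matrix $\mathbf K_n(\cdot,\cdot,\mathbf e_I)$. Let $p=2\lceil\log d\rceil$. Define a tensor $\mathbf S_n$ of order $k=p(n-2)$ by
$$(\mathbf S_n)_{I_1,\dots,I_p}=\mathrm{tr}(\mathbf M_{I_1}\cdots\mathbf M_{I_p}).$$
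Lemma B.1, applied to each column, gives $\sum_I\|\mathbf M_I\mathbf X\|^2\le\Lambda^n\|\mathbf X\|^2$ for every matrix $\mathbf X$. Iterating this and using $\mathrm{tr}(\mathbf X)^2\le d\|\mathbf X\|^2$, we obtain $\|\mathbf S_n\|\le d\Lambda^{np/2}$.

If $|K_n|>R^{-n}$, then since $p$ is even,
$$\mathbf S_n(\mathbf v,\dots,\mathbf v)=\mathrm{tr}\big(\mathbf K_n(\cdot,\cdot,\mathbf v,\dots,\mathbf v)^p\big)\ge K_n^p>R^{-np}\ge J^{-k}\|\mathbf S_n\|.$$
The last step uses $np\le3k$ and $d\le e^k$. So Lemma B.2 applies here as well. A contraction of $\mathbf S_n$ consists of $d$ traces of matrix products and takes time $d^{O(R)}$.

We now have at most $2R$ tensors, each of order at most $Rp$. For every tensor and every slot, add $d^{O(R^7)}\log(1/\delta)$ independent contractions to the list, normalized and with zero vectors discarded. For a fixed irregular $\mathbf v$, some tensor and slot give correlation at least $2\rho$ with probability at least $e^{-10J^2Rp}=d^{-O(R^7)}$ per trial. The failure probability for $\mathbf v$ can thus be made at most $(9J)^{-d}\delta^{d^R}$. The set of irregular directions contains a $\rho$-net of itself of size at most $(9J)^d$. A union bound over this net finishes the proof. ∎

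*Proof of Theorem 2.5.* **Splitting a cell.** Let $P_A$ be $R$-Poincaré, and work in coordinates in which it is isotropic. Let $\mathbf u$ be a unit vector and $W=4\sqrt{5\Lambda}/\rho$. Cut $[-W,W]$ into intervals of length at most $\rho/4$, and add the two remaining rays. The *split of $A$ along $\mathbf u$* is the partition of $A$ according to the piece that contains $s=\mathbf u\cdot\mathbf x$. It has at most $\nu=O(\rho^{-2})$ parts. Let $\mathcal G$ be the $\sigma$-field they generate.

Approximate $s$ by an endpoint on each interval, and by $0$ on the rays. Lemma A.3 gives
$$\|s-\mathbf E[s\mid\mathcal G]\|_{P_A}^2\le\rho^2/16+5\Lambda/W^2\le\rho^2/4.$$
If $t=\mathbf v\cdot\mathbf x$ with $\|\mathbf v\|=1$ and $|\mathbf u\cdot\mathbf v|\ge\rho$, then
$$\rho\le|\mathbf E[ts]|\le\big|\mathbf E[t\,\mathbf E[s\mid\mathcal G]]\big|+\rho/2\le\|\mathbf E[t\mid\mathcal G]\|_{P_A}+\rho/2.$$
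By the law of total variance,
$$\mathbf E_{P_A}[\mathrm{Var}(t\mid\mathcal G)]\le1-\rho^2/4.\tag{7}$$

**The algorithm.** Set
$$m_0=\lceil4\rho^{-2}\log(2+2t_0^2)\rceil,\qquad m=m_0\lceil20\Lambda L\rceil=O(R^8),\qquad\omega=\zeta\nu^{-m}.$$
Grow a tree of cells with root $\mathbb R^d$. A node $A$ is expanded if its depth is less than $m$, its mass is at least $\omega$, and $P_A$ is $R$-Poincaré. To expand it, compute the list of Lemma B.3 for $P_A$ in isotropic coordinates. Its children are all parts of the splits along all vectors in the list. Output the family $\mathcal F$ of all nodes of mass at least $\omega$.

Every node is a $2m$-cell. Since $\log^m(1/\delta)\le m!/\delta$, the number of nodes is at most $(2\nu\Xi)^m\le d^{O(R^{15})}/\delta$. This gives the running time. The probability that any list fails is at most $d^{O(R^{15})}\delta^{d^R-1}\le\delta$, because $R\ge C$.

**The partition for $a$.** Assume that no list fails and that $P_A$ is $R$-Poincaré for every $A\in\mathcal F$. Fix a non-constant $a$. Call a node $A$ *active* if $P(A)\ge\omega$ and $a$ is neither regular nor decided under $P_A$.

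Starting at the root, split each active node of depth less than $m$ along one list vector that is $\rho$-correlated with the direction of $a$ in that node's isotropic coordinates. This selects a subtree with at most $\nu^m$ leaves, and these leaves partition $\mathbb R^d$. The leaves of mass below $\omega$ have total mass at most $\zeta$. It remains to show that the active leaves, all of which have depth $m$, have total mass at most $\zeta$.

Let $A$ be an active node of the subtree of depth at most $m-m_0$. Let $U$ be the union of its active descendants $A'$ in the subtree that lie $m_0$ levels below it. Since $a$ is not decided on $A'$, we have $\mathbf E_{P_{A'}}[a^2]\le(1+t_0^2)\mathrm{Var}_{P_{A'}}(a)$. Applying (7) at each level,
$$\mathbf E_{P_A}[a^2\mathbb 1_U]\le(1+t_0^2)(1-\rho^2/4)^{m_0}\,\mathrm{Var}_{P_A}(a)\le\tfrac12\mathbf E_{P_A}[a^2].$$
So $A\setminus U$ carries at least half of $\mathbf E_{P_A}[a^2]$. By Cauchy–Schwarz and Lemma A.3, $P_A(A\setminus U)\ge1/(20\Lambda)$.

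The active mass therefore shrinks by a factor $1-1/(20\Lambda)$ every $m_0$ levels. At depth $m$ it is at most $e^{-L}\le\zeta$. ∎

## C Omitted Proofs for the Band Conditions

*Proof of Lemma 3.2.* Write $\ell=\sigma(z-b)$, where $\sigma>0$ and $z$ has mean $0$ and variance $1$ under $D$. By symmetry assume $b\ge0$. The bias assumption and Fact A.1 give $b\le1+\log(2/\gamma)$. By (2), $\gamma^{O(1)}\le\sigma\le\sqrt2$.

Fix $a$ with $\|a\|=1$. Choose an affine $u$ such that $(z,u)$ is isotropic and $a=\alpha_0+\alpha_1(z-b)+\alpha_2u$. By (2), $\alpha_1^2+\alpha_2^2\le2$ and $|\alpha_0|\le\sqrt2(1+b)$. Let $\varphi$ be the density of $(z,u)$. All bounds below are uniform in $a$.

*A square on which $\varphi$ is large.* The set $\{z>b+\gamma/4\}$ has mass at least $\gamma/4$. The complement of the centered disc of radius $4/\sqrt\gamma$ has mass at most $\gamma/8$. So that disc contains a point $(z_1,u_1)$ with $z_1>b+\gamma/4$ and $\varphi(z_1,u_1)\ge\gamma^{O(1)}$.

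By log-concavity and Fact A.1, $\varphi\ge\gamma^{O(1)}$ on the convex hull of this point and the centered disc of radius $1/9$. The hull contains the disc of radius $(1-b/z_1)/9$ around $(b,u_0)$, where $u_0=bu_1/z_1$. Hence, for some $\varrho=\gamma^{O(1)}$,
$$\varphi\ge\varrho\ \text{ on }\ [b-\varrho,b+\varrho]\times[u_0-\varrho,u_0+\varrho],\qquad|u_0|\le4/\sqrt\gamma.\tag{8}$$
Let $s\le\sigma\varrho/2$. Each $B\in\{B_s^+,B_s^-\}$ confines $z$ to an interval of length $s/\sigma$ with endpoint $b$.

*(B1).* By (8), $D(B)\ge2\varrho^2s/\sigma$. The exponential decay of $\varphi$ gives $\mathbf E_D[a^2\mathbb 1_B]\le\gamma^{-O(1)}s$.

*(B2).* If $a\perp\ell$, then $\alpha_0+\alpha_2u=a-(\alpha_1/\sigma)\ell$ has coefficient norm at least $1$. So $\alpha_0^2+\alpha_2^2\ge1/2$ by (2). Since $D(B)\le s/\sigma$, the density of $u$ under $D_B$ is at least $\varrho$ on $[u_0-\varrho,u_0+\varrho]$. Thus
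$$\|\alpha_0+\alpha_2u\|_{D_B}\ge\gamma^{O(1)}\big(|\alpha_0+\alpha_2u_0|+|\alpha_2|\big)\ge\gamma^{O(1)}.$$
On $B$, the remaining term $\alpha_1(z-b)$ has absolute value at most $\sqrt2s/\sigma$. This is negligible once $s$ is below a large enough power of $\gamma$.

*(B3).* Let $F_0,F_+,F_-$ be the functions $z\mapsto\int\varphi(z,u)\psi(u)\,du$ for $\psi=1$, $(u-u_0)_+$ and $(u-u_0)_-$ respectively. Each $\psi$ is log-concave, so each of these functions is log-concave. By (8) and Fact A.1, they lie between $\gamma^{O(1)}$ and $\gamma^{-O(1)}$ on $[b-\varrho,b+\varrho]$. Their logarithms are concave, and hence $\gamma^{-O(1)}$-Lipschitz on $[b-\varrho/2,b+\varrho/2]$. The same then holds for
$$\mathbf E[u\mid z]=u_0+\frac{F_+(z)-F_-(z)}{F_0(z)},$$
and so for $\mathbf E[a\mid z]$. The means of $a$ on $B_s^+$ and $B_s^-$ therefore differ by at most $\gamma^{-O(1)}s$.

*(B4).* This follows from Fact 2.1, because $D_B$ is log-concave.

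Choose $\kappa=\gamma^{O(1)}$ so that all these conditions hold for $D$ even with $2\kappa$ in place of $\kappa$. Now consider the empirical distribution. Almost surely no sample has $\ell=0$. Conditions (B1)–(B3) and the global second-moment bound concern $O(\log(1/s_{\min}))$ matrices of the form $\mathbf E[\bar{\mathbf x}\bar{\mathbf x}^\top\mathbb 1_B]$, and they hold for $D$ with a factor of $2$ to spare. It suffices to estimate these matrices to accuracy $s_{\min}^{O(1)}$. By Chebyshev's inequality, $\mathrm{poly}(d/s_{\min})$ samples do this. Condition (B4) follows from Lemma 2.6 applied to each $D_B$. ∎

*Proof of Lemma 3.3.* For every affine $a'$ and every dyadic $s\ge s_{\min}$,
$$\mathbf E_P[a'^2\,\mathbb 1\{|\ell|\le s\}]\le4s\|a'\|^2/\kappa.$$
This follows from (B1) if $s\le\kappa$, and from the global second-moment bound otherwise. Taking $a'=1$ gives the first part of (a). On $\mathcal E$ we have $|\ell(\mathbf x)|\le|(a-\ell)(\mathbf x)|$. Taking $a'=a-\ell$ and summing over the shells $2^js<|\ell|\le2^{j+1}s$,
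$$P(\mathcal E\cap\{|\ell|>s\})\le\sum_{j\ge0}\frac{4\cdot2^{j+1}s\Delta^2}{\kappa\,4^js^2}=\frac{16\Delta^2}{\kappa s}.$$
This proves (a). Applying (a) with a dyadic $s\in[\kappa\epsilon/32,\kappa\epsilon/16]$ gives $\epsilon/2\le\epsilon/4+512\Delta^2/(\kappa^2\epsilon)$. Hence $\Delta\ge\kappa\epsilon/50$.

For (b), write $a=\lambda\ell+a_\perp$ with $a_\perp\perp\ell$. If $\lambda\ge0$, let $\tilde a=a$. Otherwise, let $\tilde a\perp\ell$ be a unit vector with $a_\perp=\|a_\perp\|\tilde a$. In both cases $\{\mathbf x:\tilde a(\mathbf x)\ell(\mathbf x)<0\}\subseteq\mathcal E$, and the component of $\tilde a$ orthogonal to $\ell$ has norm at least $\Delta/2$.

Choose a dyadic $s\in[c_1\kappa^2\Delta,\,2c_1\kappa^2\Delta)$. It lies in $[s_{\min},\kappa]$. Suppose that $P_B(\mathcal E)<c_0$ for both $B=B_s^\pm$. On $B=B_s^\pm$, put $X=\pm\tilde a(\mathbf x)$, which is negative only on $\mathcal E$. By (B4), Lemma A.3 and Hölder's inequality, $\mathbf E_{P_B}|X|\ge\|X\|_{P_B}/\sqrt{5\Lambda}$. By Cauchy–Schwarz, $\mathbf E_{P_B}[X_-]\le\sqrt{c_0}\,\|X\|_{P_B}$. Therefore
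$$\mathbf E_{P_B}[X]=\mathbf E_{P_B}|X|-2\,\mathbf E_{P_B}[X_-]\ge\frac{\|X\|_{P_B}}{2\sqrt{5\Lambda}}\ge\frac{\kappa\Delta/2-s}{2\sqrt{5\Lambda}},$$
where the last step uses (B2) and $|\ell|\le s$ on $B$.

The two means of $X$ are non-negative, and by (B3) their sum is at most $s/\kappa$. So $\kappa\Delta/2\le s+2\sqrt{5\Lambda}\,s/\kappa\le6\sqrt\Lambda\,s/\kappa$. This contradicts $s<\kappa^2\Delta/(20\sqrt\Lambda)$. ∎
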